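# Box dimension of quadratic Julia sets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a quadratic polynomial, with a Siegel disc of bounded type, whose Julia set $J$ satisfies
$$\dim_{\mathrm H}J\le\underline{\dim}_{\mathrm B}J<\overline{\dim}_{\mathrm B}J=\dim_{\mathrm P}J<2 .$$
Thus the box dimension of a rational Julia set need not exist, and its Hausdorff and packing dimensions can differ. We also find a quadratic Julia set of zero area whose Hausdorff dimension exceeds its hyperbolic dimension. This disproves an equality suggested by Avila & Lyubich. Both results follow from two estimates which show that the dimension is unstable under changes to the tail of the continued fraction of the rotation number.

## 1. Introduction

### 1.1. Julia sets and box dimension

For a bounded set $E\subset\mathbb C$, let $N_r(E)$ be the smallest cardinality of a cover of $E$ by open discs of radius $r$. The lower and upper box dimensions of $E$ are the lower and upper limits of $\log N_r(E)/\log(1/r)$ as $r\to0$. The box dimension *exists* if they agree.

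For the Julia set of a hyperbolic rational map, the Hausdorff and box dimensions are equal. The same is known under much weaker hypotheses:

- for parabolic and critically non-recurrent maps (see the survey [Urb03]);
- under Collet–Eckmann and summability conditions [Prz98, GS09];
- for Feigenbaum Julia sets of zero area [AL08].

Equality is trivial when the Hausdorff dimension is $2$, as in [Shi98, BC12]. This leaves the following basic problem.

**Question.** Does the box dimension of every rational Julia set exist? Is it always equal to the Hausdorff dimension?

Counterexamples are known in neighbouring settings. Hausdorff and box dimensions can differ for transcendental meromorphic functions [Sta01]. The box dimension can fail to exist for invariant sets of non-conformal toral maps [Jur23], for infinitely generated self-conformal sets [BR24], for bi-Lipschitz attractors [BBFLX25], and for self-affine sets [SA26]. We know of no earlier counterexample among rational maps. We answer both parts of the question in degree two.

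**Theorem A.** *There is a quadratic polynomial whose Julia set $J$ satisfies*
$$\dim_{\mathrm H}J\le\underline{\dim}_{\mathrm B}J<\overline{\dim}_{\mathrm B}J=\dim_{\mathrm P}J<2 .$$

### 1.2. Quadratic Siegel polynomials

Our examples belong to the family
$$Q_\alpha(z)=e^{2\pi i\alpha}z+\tfrac{27}{16}e^{4\pi i\alpha}z^2,$$
normalised so that the critical value is $v=-4/27$. For irrational $\alpha=\alpha_0\in(0,1)$, write $1/\alpha_n=a_n+\alpha_{n+1}$ with $a_n\in\mathbb N$ and $\alpha_{n+1}\in(0,1)$. We always assume that $\alpha$ has *bounded type*, meaning that $\sup a_n<\infty$.

By the theorem of Douady, Ghys, Herman and Świątek (see [Dou87, McM98]), the Siegel disc of $Q_\alpha$ is a quasidisc whose boundary contains the critical point. Its linearising map extends quasiconformally to $\mathbb C$, with dilatation bounded in terms of $\sup a_n$. Petersen [Pet96] proved that the Julia set $J_\alpha$ is locally connected and has zero area. McMullen [McM98] proved that it is porous, so $\overline{\dim}_{\mathrm B}J_\alpha<2$.

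The *hyperbolic dimension* $\dim_{\mathrm{hyp}}J$ is the supremum of the Hausdorff dimensions of compact invariant sets on which the map is expanding [Shi98]. Avila & Lyubich [AL22] found the first rational maps with $\dim_{\mathrm{hyp}}J<\dim_{\mathrm H}J$. Their Julia sets have positive area, and they suggested that equality might hold whenever the area is zero. It does not.

**Theorem B.** *There is a quadratic irrational $\alpha$ such that $\dim_{\mathrm{hyp}}J_\alpha<\dim_{\mathrm H}J_\alpha<2$.*

### 1.3. Dependence on the tail of the rotation number

Given integers $M<N$ and $L$, let $\mathcal A$ be the set of $\alpha$ whose partial quotients lie in $\{M,N\}$, with every $N$ immediately preceded by at least $L$ copies of $M$. Let $\theta$ be the number all of whose partial quotients equal $M$. Theorems A and B will follow from our main estimate.

**Theorem C.** *For every sufficiently large $M$ there are $A,c,C>0$ with the following property. Let $L$ be sufficiently large, let $N=\lceil\exp(A\theta^{-L})\rceil$, and let $\alpha\in\mathcal A$.*

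1. *If $a_n=M$ for all large $n$, then $\overline{\dim}_{\mathrm B}J_\alpha\le 2-cL/\log N$.*
2. *If $(a_n)$ eventually repeats the block consisting of $L$ copies of $M$ and one $N$, then $\dim_{\mathrm H}J_\alpha\ge2-C/\log N$.*

Some comments on the proof and its sources are in order.

1. The guiding idea is that of Banaji & Rutar [BR24]. For an infinite conformal system, the covering numbers come from a competition between two contributions. One is recurrent and has the same exponent at all scales. The other comes from the accumulating fixed points, and can be switched on and off over long ranges of scales. Here the first role is played by orbits which keep returning to a fixed renormalisation level. The second is played by orbits which descend through the levels, and the switch is the continued fraction of $\alpha$.
2. A partial quotient $N$ cuts thin fjords into the Siegel disc. For our choice of $N$, they are deep enough to occupy a definite proportion of the area $L$ levels higher up. This is the density phenomenon of Buff & Chéritat [BC12]. With definite probability, an orbit can therefore descend $L+1$ levels while gaining a power of $N$ in its derivative. This gives (2).
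3. An orbit climbs only one level at a time, and at each level a definite proportion of its neighbours fall into the Siegel disc. This gives the factor $L$ in (1). Comparing probabilities of descent and escape goes back to [AL08].
4. The uniform geometry comes from Inou–Shishikura renormalisation [IS08]. We move through the resulting tower in the manner of [BC12, Che19].

### 1.4. Further research

We do not determine whether the first inequality in Theorem A can be strict. It would also be interesting to find an asymptotic formula for $N_r(J_\alpha)$ in the spirit of [BR24], and to decide whether the gap in Theorem B occurs for the golden mean.

### 1.5. Notation, conventions, and structure of paper

We write $X\lesssim Y$ if $X\le CY$, and $X\approx Y$ if also $Y\lesssim X$. In §2 the constants are absolute. From §3 onwards they may depend on $M$, but not on $L$, $N$, $\alpha$ or the level. Further dependence is shown by a subscript. Conformal maps are injective and may reverse orientation. For a disc $B$, the concentric disc of twice the radius is $2B$.

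In §2 we study one step of renormalisation, and in §3 the whole tower. We prove Theorem C in §4 and deduce Theorems A and B in §5.

## 2. One step of renormalisation

In this section, we recall the results we need and derive some uniform estimates from them. Call $\alpha$ *admissible* if it has bounded type and all $a_n\ge M$. We will increase $M$ finitely many times.

### 2.1. The Inou–Shishikura class

Let $P(z)=z(1+z)^2$. Let $U$ be the image under $z\mapsto-4z/(1+z)^2$ of the exterior, in the sphere, of the ellipse
$$\Big(\frac{x+0.18}{1.24}\Big)^2+\Big(\frac y{1.04}\Big)^2=1 .$$
This Jordan domain contains $0$ and the critical point $-1/3$, and its closure misses $(-\infty,-1]$.

The class $\mathcal{IS}_\alpha$ consists of the maps $f=P\circ\varphi^{-1}$ on $\operatorname{Dom}f=\varphi(U)$, where $\varphi$ is univalent on $U$, $\varphi(0)=0$ and $\varphi'(0)=e^{-2\pi i\alpha}$. The union of these classes is compact by Koebe's theorem. Put $\operatorname{Exp}w=v\,\overline{e^{2\pi iw}}$. Lifts are taken with respect to $\operatorname{Exp}$ unless stated otherwise.

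**Theorem 2.1.** *There are integers $\kappa,k_0$ and Jordan domains $V_0\Subset U\Subset U'$ such that the following hold for admissible $\alpha$ and $f\in\mathcal{IS}_\alpha\cup\{Q_\alpha\}$.*

1. *The map $f$ has a fixed point $\sigma$ with $|\sigma|\approx\alpha$. With $a=\lfloor1/\alpha\rfloor-\kappa$, there is a bounded univalent map $\Psi\colon\{0<\operatorname{Re}w<a\}\to\mathbb C\setminus\{0\}$ with $\Psi(1)=v$ and $f(\Psi(w))=\Psi(w+1)$. It tends to $0$ as $\operatorname{Im}w\to+\infty$ and to $\sigma$ as $\operatorname{Im}w\to-\infty$, and $\arg\Psi$ varies by at most $2\pi\kappa$. It depends continuously on $f$. Along convergent sequences of maps with $\alpha\to0$, the functions $\Psi^{-1}$ and $\Psi^{-1}-1/\alpha$ converge to attracting and repelling Fatou coordinates of the limit.*
2. *There is a map $\mathcal Rf\in\mathcal{IS}_{\alpha_1}$, depending continuously on $f$, whose $\varphi$ extends univalently to $U'$. Every non-zero point of $\operatorname{Dom}\mathcal Rf$ has a lift $s$ near which $f^k\circ\Psi=\Psi\circ G$. Here $1\le k\le k_0$, and $G$ is a local lift of $\mathcal Rf$ with $0<\operatorname{Re}G(s)<2$.*
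3. *The Siegel disc $\Delta_f$ is a quasidisc whose boundary contains the critical point. If $f\in\mathcal{IS}_\alpha$, then $\overline{\Delta}_f\subset\varphi(V_0)$.*
4. *In each of the families $Q_\alpha$ and $P(e^{2\pi i\alpha}z)$, the closed Siegel disc is upper semicontinuous in the admissible parameter $\alpha$.*
5. *We have $\operatorname{dist}(0,\partial\Delta_f)\gtrsim\exp\big(-\sum_{n\ge0}\alpha_0\cdots\alpha_{n-1}\log(1/\alpha_n)\big)$.*

Parts (1) and (2) are due to Inou & Shishikura [IS08], with the uniform bounds of [BC12, Propositions 12 and 13] and [Che19, §2]; see also [SY, §2]. For the first assertion of (3), see [Yam08, AL22, SY]. The second is the uniform compact containment of the post-critical set in the domain [Che19]. Part (4) is [Che19, Theorem D], and (5) is due to Yoccoz [Yoc95].

Write $\mathcal{IS}'_\alpha$ for the subclass in which $\varphi$ extends univalently to $U'$. Fix a smooth Jordan domain $V_1$ with $V_0\Subset V_1\Subset U$. Put $\mathcal V_f=\varphi(V_1)$, or $\mathcal V_f=B(0,10)$ if $f=Q_\alpha$. For $f\in\mathcal{IS}_\alpha$, the curve $f(\partial\mathcal V_f)=P(\partial V_1)$ winds once around $0$ and twice around $v$. Since $\Delta_f\cup\{v\}$ is connected,
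$$f(\partial\mathcal V_f)\cap\Delta_f\neq\varnothing.\tag{2.1}$$

In (2) we have $\operatorname{Re}s\ge a-k$, since otherwise $G$ would be a translation by an integer. Set $\Sigma'=\{1<\operatorname{Re}w<a-k_0\}$. Composing with forward translations gives the following, for any local lift $G$ of $(\mathcal Rf)^j$ with $j\ge1$:
$$w,G(w)\in\Sigma'\quad\Longrightarrow\quad f^t\circ\Psi=\Psi\circ G\text{ near }w,\text{ for some }t\ge j.\tag{2.2}$$
We will work in the narrower strip $\Sigma_f=\{1<\operatorname{Re}w<a-k_1\}$, where $k_1=2k_0+4$. The *margin* of a point of $\Sigma_f$ is its distance to $\partial\Sigma_f$.

### 2.2. Dynamics near the two fixed points

Let $\tau(\xi)=\sigma/(1-e^{-2\pi i\alpha\xi})$ and $d(\xi)=\operatorname{dist}(\xi,\alpha^{-1}\mathbb Z)$. Direct computation gives
$$|\tau|\lesssim\alpha+1/d,\qquad|\tau|\gtrsim1/d\ \text{ if }d\le1/\alpha,\qquad|\tau'|\approx|\tau|\,|\tau-\sigma|.\tag{2.3}$$

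We recall how $\Psi$ is constructed [Shi98, Shi00, Che19]. There is an absolute $R_0$ such that, on the region
$$R_0-|\operatorname{Im}\xi|<\operatorname{Re}\xi<1/\alpha-R_0+|\operatorname{Im}\xi|,$$
the map $f$ lifts under $\tau$ to $\hat f(\xi)=\xi+1+O(|\tau(\xi)|)$. On this region there is a univalent $\Phi$ with $\Phi\circ\hat f=\Phi+1$, and $\Psi$ is the continuation of $\tau\circ\Phi^{-1}$.

Consider the smaller region
$$\mathcal Q=\{-\tfrac12|\operatorname{Im}\xi|\le\operatorname{Re}\xi\le1/\alpha+\tfrac12|\operatorname{Im}\xi|,\ d(\xi)\ge R\}.$$
There Koebe's theorem gives $\Phi'(\xi)(\hat f(\xi)-\xi)=1+O(1/d)$, so $\Phi'=1+O(|\tau|+1/d)$. By the last sentence of Theorem 2.1(1), $\Phi(\xi)-\xi$ is bounded at base points at a fixed distance from $0$ and from $1/\alpha$. Integrating from these points, and taking $R$ and then $M$ large, we get
$$|\Phi'-1|\le\tfrac1{100}\quad\text{and}\quad|\Phi(\xi)-\xi|\le\tfrac1{100}d(\xi)\quad\text{on }\mathcal Q.\tag{2.4}$$
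Since $\tau$ decays exponentially at $+i\infty$, we also have $\Phi(\xi)-\xi=O_\alpha(\log d)$ on the upper half of $\mathcal Q$.

By Rouché's theorem, $\Psi(w)=\tau(\Phi^{-1}(w))$ when $d(w)\ge2R$. For such $w$, the first two bounds in (2.3) hold for $\Psi$ as well.

Fix a large absolute constant $m_0\ge2R$. We first follow orbits through the lower end of the strip.

**Lemma 2.2.** *For every sufficiently large absolute constant $H$, the following holds. If $w\in\Sigma_f$ and $\operatorname{Im}w\le-H$, then $f^j\circ\Psi=\Psi\circ G$ near $w$, where $j\ge1$ and*
$$|G'(w)|\approx1,\qquad-H<\operatorname{Im}G(w)\le-H/2 .$$
*We may place $\operatorname{Re}G(w)$ in any unit interval of margin at least $m_0$. The orbit stays within $O(\alpha+1/H)$ of $0$.*

*Proof.* On the cone $|\operatorname{Re}w-1/\alpha|\le|\operatorname{Im}w|/4$, $\operatorname{Im}w\le-2R$, define
$$E(w)=\Phi(\Phi^{-1}(w)-1/\alpha).$$
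The points $w$ and $E(w)$ have the same image under $\tau\circ\Phi^{-1}$. The function $E-\mathrm{id}$ is $1$-periodic with bounded derivative. It therefore extends to a lower half-plane, with
$$E(w)=w+\beta+O(e^{2\pi\operatorname{Im}w}),\qquad E'(w)=1+O(e^{2\pi\operatorname{Im}w}).$$

As $\operatorname{Im}\xi\to-\infty$ we have $\hat f(\xi)-\xi\to\nu$, where $f'(\sigma)=e^{-2\pi i\alpha\nu}$, and $\Phi'\to1/\nu$. Hence $\beta=2\pi i/\log f'(\sigma)$. Suppose that $f$ tends to a parabolic map $z+p_2z^2+p_3z^3+\cdots$. The holomorphic index formula gives
$$\beta+1/\alpha\to2\pi i\gamma,\qquad\gamma=1-p_3/p_2^2 .$$

We claim that $\operatorname{Re}\gamma>0$. For $Q_0$ we have $\gamma=1$. For a map in $\mathcal{IS}_0$ we use the coordinate $Z=-4/z$, as in [IS08]. The map becomes $\tilde P\circ\tilde\varphi^{-1}$, where
$$\tilde P(Z)=\frac{Z(1+1/Z)^6}{(1-1/Z)^4}=Z+10+\frac{49}Z+\cdots,\qquad\tilde\varphi(Z)=Z+c_0+\frac{c_1}Z+\cdots.$$
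The map $\tilde\varphi$ is univalent and non-zero on $|Z|>1.42$. The classical coefficient bounds give $|c_0|\le2.84$ and $|c_1|\le1.42^2$. Thus $\gamma=(49-c_1)/(10-c_0)^2$ has $|\arg\gamma|<0.7$, proving the claim.

By compactness, for large $M$ we have $\operatorname{Im}\beta\approx1$ and $\beta+1/\alpha=O(1)$. Now translate $w$ forwards until its real part is within $1$ of $1/\alpha$, apply $E$, and repeat. Each round raises the imaginary part by an amount $\approx1$. Stop when it exceeds $-H$, and translate to the prescribed interval. The errors in $E'$ are summable, so $|G'(w)|\approx1$. ∎

Fix $H$ so large that $|\operatorname{Exp}(-iH/2)|$ exceeds the modulus of every point of $\overline{\mathcal V}_f\cup f(\overline{\mathcal V}_f)$, for all $f$.

**Lemma 2.3.** *For every sufficiently small absolute $r_*>0$ and large $M$, the following holds. For $\zeta=\operatorname{Exp}u\in B(0,r_*)\setminus\{\sigma\}$ there are $j\ge1$, a point $w\in\Sigma_f$ of margin at least $m_0+3$, and a univalent $\psi$ on $B(w,3)$ with $\psi(w)=\zeta$ and $f^j\circ\psi=\Psi$. Moreover:*

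1. *$|\psi'|\approx|\psi|\,|\psi-\sigma|$ and $j\lesssim1+|\operatorname{Im}w|$, and the orbits involved stay within $O(r_*)$ of $0$.*
2. *$\operatorname{Im}w\le\alpha^{-1}\operatorname{Im}u+O_\alpha(\log(2+|\operatorname{Im}u|))$, with equality if $|\zeta|\le|\sigma|/3$.*
3. *If $|\arg(-\zeta/\sigma)|\le\pi/4$, then $\operatorname{Im}w\gtrsim\min\{1/|\zeta|,1/\alpha\}$.*
4. *If $|\zeta-\sigma|\le|\sigma|/3$, or if $|\zeta|\ge10|\sigma|$ and $|\arg(\zeta/\sigma)|\le\pi/4$, then $\operatorname{Im}w\le-H$.*

*Proof.* The preimages of $\zeta$ under $\tau$ are the values of
$$\xi=\frac i{2\pi\alpha}\log(1-\sigma/\zeta).\tag{2.5}$$
Choose the one with $0\le\operatorname{Re}\xi+|\operatorname{Im}\xi|/4<1/\alpha$. By (2.3), $d(\xi)\gtrsim\min\{1/|\zeta|,1/\alpha\}$, which we may assume is much larger than $m_0$. By (2.4), $1/\alpha-\operatorname{Re}\Phi(\xi)\ge d(\xi)/6$.

Let $j\ge1$ be least such that $w=\Phi(\xi)+j$ has real part at least $m_0+4$, and put $\psi=\tau\circ\Phi^{-1}(\cdot-j)$. If $j>1$, then $|\operatorname{Re}\xi|\le|\operatorname{Im}\xi|/4$. So in all cases the orbit under $\hat f$ stays in $\mathcal Q$, with $d\approx d(\xi)$. Now (1) follows from (2.3) and (2.4).

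We have $\operatorname{Im}w=\operatorname{Im}\Phi(\xi)$, so (2) follows from (2.5) and the logarithmic bound on $\Phi-\mathrm{id}$. Finally, (2.5) gives $\operatorname{Im}\xi\ge d(\xi)/6$ in case (3), and $\operatorname{Im}\xi\le-d(\xi)/6$ in case (4). Apply (2.4). ∎

We call $w$ the *gate image* of $\zeta$.

### 2.3. Siegel discs

Let $r_f\colon\overline\Delta_f\to[0,1]$ be the modulus of the linearising coordinate. Every orbit in $\overline\Delta_f$ is dense in a level set of $r_f$. The next lemma is a form of the usual correspondence between the Siegel discs of $f$ and $\mathcal Rf$.

**Lemma 2.4.** *For $w\in\Sigma_f$, we have $\Psi(w)\in\overline\Delta_f$ if and only if $\operatorname{Exp}w\in\overline\Delta_{\mathcal Rf}$. In that case $r_f(\Psi(w))=r_{\mathcal Rf}(\operatorname{Exp}w)^\alpha$. Every point of $\overline\Delta_f\setminus\{0\}$ enters $\Psi(\Sigma_f)$ within $k_1$ iterates.*

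*Proof.* Let $w\in\Sigma'$ be a lift of $\zeta\in\Delta_{\mathcal Rf}\setminus\{0\}$. By (2.2), $\Psi(w)$ is recurrent and its orbit avoids the critical point. By recurrence, the condition $\Psi(w)\in\Delta_f$ depends only on $\zeta$.

This condition is open and holds near $0$. It is also relatively closed: preimages of the critical point are dense in $\partial\Delta_f$, so no such $\Psi(w)$ lies on $\partial\Delta_f$. Hence it always holds, and taking closures proves one implication.

The function $\zeta\mapsto\log r_f(\Psi(w))$ is harmonic and $\mathcal Rf$-invariant. It tends to $0$ at $v$ and is asymptotic to $\alpha\log|\zeta|$ at $0$. This proves the formula. In particular, every invariant circle in $\overline\Delta_f$ meets
$$X=\{\Psi(w):2\le\operatorname{Re}w\le a-k_0-1,\ \operatorname{Exp}w\in\overline\Delta_{\mathcal Rf}\}.$$

Orbits in $X$ return to $X$ within $k_1$ iterates, and $X\cup\{0\}$ is compact. So every point of $\overline\Delta_f\setminus\{0\}$ enters $X$ within $k_1$ iterates. If this point is $\Psi(w)$ with $w\in\Sigma_f$, injectivity of $\Psi$ gives $\operatorname{Exp}w\in\overline\Delta_{\mathcal Rf}$.

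For the last assertion, an orbit in $X$ passes from $\operatorname{Re}w>a-k_1-1$ to $2\le\operatorname{Re}w<3$ in at most $k_1+k_0+3$ steps. So the same compactness argument gives entry to $\Psi(\Sigma_f)$ within an absolute number of iterates. We use the symbol $k_1$ for this larger bound in the last assertion only; the strip $\Sigma_f$ is unchanged. ∎

**Lemma 2.5.** *The Siegel discs of the maps in $\mathcal{IS}'_\theta$ are $K$-quasidiscs, where $K$ depends only on $M$. If maps $f_i$ in the classes $\mathcal{IS}'$, with admissible rotation numbers, converge to $g\in\mathcal{IS}'_\theta$, then $\limsup\overline\Delta_{f_i}\subset\overline\Delta_g$.*

*Proof.* We use a holomorphic motion of the critical orbit, as in [IS08]. Let $\eta\colon(\mathbb D,0)\to(U',0)$ be a Riemann map, and choose $s<1$ with $\overline U\subset\eta(s\mathbb D)$. Given $P\circ\varphi^{-1}\in\mathcal{IS}'_\alpha$, set
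$$\varphi_t(z)=t^{-1}\varphi\big(\eta(t\eta^{-1}(z))\big),\qquad|t|<1/s .$$
The maps $P\circ\varphi_t^{-1}$ form a holomorphic family in $\mathcal{IS}_\alpha$, and the member at $t=0$ depends only on $\alpha$. Their critical orbits are infinite by Theorem 2.1(3), so they move holomorphically.

By Słodkowski's theorem [Sło91], the critical orbits of any two maps in $\mathcal{IS}'_\alpha$ are matched by a uniformly quasiconformal homeomorphism of $\mathbb C$ fixing $0$ and $v$. Such a homeomorphism also matches the Siegel discs. Comparing with $P(e^{2\pi i\alpha}z)$ proves the first claim. The second follows from Theorem 2.1(4), since any limit of these homeomorphisms matches the limiting critical orbits. ∎

### 2.4. The inner region

Given $\delta>0$, let $W_f$ be the complement of the unbounded component of $\{z:\operatorname{dist}(z,\Delta_f)>\delta\}$.

**Lemma 2.6.** *There are absolute constants $\delta,T>0$ such that, for large $M$, admissible $\alpha$ and $f\in\mathcal{IS}'_\alpha\cup\{Q_\alpha\}$:*

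1. *every point of $W_f$ enters $B(0,r_*)$ within $T$ iterates, and its orbit lies in $\mathcal V_f$ until then;*
2. *some $w\in\Sigma_f$ of margin at least $m_0$ satisfies $|w-1/\alpha|\le T$, $\Psi(w)\notin W_f$ and $\operatorname{Exp}w\notin\operatorname{Dom}\mathcal Rf$.*

*Proof.* Suppose that the statement fails for maps $f_i$ with $\delta=1/i$, $T=i$ and rotation numbers tending to $0$. Pass to a subsequence so that $f_i\to g$ and $\overline\Delta_{f_i}\to X$ in the Hausdorff metric. Then $g(X)\subset X\subset\mathcal V_g$.

We claim that $g^n\to0$ pointwise on $X$. Let $z=\lim z_i$ with $z_i\in\overline\Delta_{f_i}$, and suppose that the orbit of $z$ never hits $0$. By Lemma 2.4 we may assume that $f_i^j(z_i)=\Psi_i(w_i)$ with $j$ fixed. By (2.3), $d(w_i)$ is bounded. After boundedly many further iterates, using Theorem 2.1(2), we may assume that $w_i$ is bounded. Then (2.3) gives $g^{j+l}(z)=O(1/l)$ for large $l$, proving the claim.

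Let $\hat X$ be the union of $X$ and the bounded components of its complement. The maximum principle gives $g(\hat X)\subset\hat X$. Integrating against harmonic measure shows that $g^n\to0$ pointwise on $\hat X$. Since $\limsup W_{f_i}\subset\hat X$, compactness gives (1) for large $i$.

The iterates of $g$ are not normal at $0$. So some $x\in B(0,r_*)$ has an orbit which leaves $\overline{\operatorname{Dom}g}$, or tends to infinity if $g=Q_0$. For large $i$, the $f_i$-orbit of $x$ escapes in bounded time.

Let $w_i$ be the gate image of $x$, with $f_i^j(x)=\Psi_i(w_i)$. Then $j$ is bounded, and hence so is $d(w_i)$. If $w_i$ were bounded, or if $\operatorname{Exp}w_i\in\operatorname{Dom}\mathcal Rf_i$, the orbit would go on to cross the whole strip. That takes unbounded time, so neither can occur. Finally, $g^j(x)\notin\hat X$. Thus (2) also holds for large $i$, a contradiction. ∎

## 3. The renormalisation tower

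In this section, we transfer these estimates to the plane of $f=Q_\alpha$, where $\alpha\in\mathcal A$ and $L$ is large.

Put $f_n=\mathcal R^nf$. Write $\Psi_n,\sigma_n,\Delta_n,\mathcal V_n,W_n$ for the objects attached to $f_n$, and put $\mathcal D_n=\operatorname{Exp}^{-1}(\overline\Delta_n)$. Let $\Delta=\Delta_0$ and $\Omega=\mathbb C\setminus\overline\Delta$, and let $\omega$ be the critical point of $f$. A level $n$ is *light* if $a_n=M$, and *heavy* if $a_n=N$.

### 3.1. Charts and scales

Let $\Sigma_0=\mathbb C$ and $\Sigma_{n+1}=\Sigma_{f_n}$. Fix $m_1$ large in terms of all the preceding absolute constants, and then fix $M$ much larger still. A point of $\Sigma_n$ is *central* if its margin is at least $m_1$.

Choose a lift $\chi_n\colon\Sigma_{n+1}\to\Sigma_n$ of $\Psi_n$ with $3m_1\le\operatorname{Re}\chi_n\le3m_1+\kappa+1$. Define
$$h_0=\operatorname{Exp},\qquad h_{n+1}=h_n\circ\chi_n .$$

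For $n\ge1$, let $F_n$ be the lift of $f_n$ with displacement less than $1/2$ at $+i\infty$. By compactness, $F_n-\mathrm{id}$ and $F_n'$ are bounded by absolute constants on a uniform neighbourhood of $\operatorname{Exp}^{-1}(\overline{\mathcal V}_n)$. We write $F_0$ for any local lift of $f$.

**Lemma 3.1.**

1. *For $n\ge1$ the map $h_n$ is conformal, and $|h_n'|\lesssim_\alpha2^{-n}$ at points of margin at least $1$. For all $n$, we have $h_n(w)\in\overline\Delta$ if and only if $w\in\mathcal D_n$.*
2. *Let $G$ be a local lift of $f_n^j$, where $j\ge1$, and let $w,G(w)\in\Sigma_n$. Then $f^t\circ h_n=h_n\circ G$ near $w$, for some $t\ge j$.*
3. *For $n\ge1$ and $G=F_n$, a single time $t=q_n$ works for all $w\in\operatorname{Exp}^{-1}(\overline{\mathcal V}_n)$ of margin at least $m_0$.*

*Proof.* For $n\ge1$, the image of $\chi_n$ lies in a strip of width $\kappa+1$ and margin at least $2m_1$. So $\chi_n$ contracts the hyperbolic metrics by a factor of at least $2$. Together with Lemma 2.4, this gives (1).

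Part (2) follows from (2.2) by induction. For (3), note that $t$ is locally constant. Every such $w$ can be joined to $+i\infty$ within $\operatorname{Exp}^{-1}(\overline{\mathcal V}_n)$ by a path of absolutely bounded width. As $m_0$ is large, this path and its image under $F_n$ stay in $\Sigma_n$. ∎

Let $\rho$ be the hyperbolic density of $\Omega$. On bounded sets, $\rho\approx1/\operatorname{dist}(\cdot,\Delta)$. If $f^t(x)\in\Omega$, define the *scale of $x$ at time $t$* by
$$\lambda_t(x)=\frac1{|(f^t)'(x)|\,\rho(f^t(x))}.$$
Since $f^t\colon f^{-t}(\Omega)\to\Omega$ is a covering and $f^{-1}(\Omega)\subset\Omega$, the scale decreases with $t$. We will use two standard facts, in which distances are hyperbolic distances in $\Omega$.

- **Expansion** [McM94, Theorem 2.25]. If $x\in f^{-t}(\Omega)$ is at bounded distance from a point of $\Omega\setminus f^{-t}(\Omega)$, then $\lambda_t(x)\le(1-c)\lambda_0(x)$.
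- **Pullback** (Koebe). Suppose that $|f^t(x)|\lesssim1$. The branch of $f^{-t}$ taking $f^t(x)$ to $x$ continues, with bounded distortion, along every path of bounded length from $f^t(x)$. Its values lie in $B(x,C\lambda_t(x))$.

### 3.2. Outer states

A *state of level $n$* is a point $w\in\Sigma_n\setminus\mathcal D_n$ with $\operatorname{Im}w\ge-H$ which satisfies one of two conditions:

- $w$ is central; or
- $w$ has margin at least $m_0$, and $\operatorname{Exp}w\notin\mathcal V_n$.

The state is *inner* if $\operatorname{Exp}w\in W_n$, and *outer* otherwise. Inner states are central. Outer states have bounded imaginary part.

**Lemma 3.2.** *Let $w$ be an outer state of level $n$.*

1. *We have $\rho(h_n(w))|h_n'(w)|\approx1$. If $w'$ is another outer state of level $n$ with $|w-w'|\lesssim1$, then $h_n(w)$ and $h_n(w')$ are at bounded distance in $\Omega$.*
2. *The point $h_n(w)$ is at bounded distance from $\Omega\setminus f^{-q_n}(\Omega)$, where $q_0=1$.*

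*Moreover, for every $n$ there is an outer state $w_*$ of level $n+1$, with $|w_*-1/\alpha_n|\le T$, such that $\chi_n(w_*)$ is an outer state of level $n$.*

*Proof.* First let $n\ge1$, and let $\Gamma=\operatorname{Exp}^{-1}(\partial\mathcal V_n)$. This periodic curve has absolutely bounded length per period, and it stays a definite distance from $\mathcal D_n$.

If $\operatorname{Exp}w\notin\mathcal V_n$, join $w$ to $\Gamma$ by moving vertically upwards. Otherwise $w$ is central. By the definition of $W_n$, a chain of boundedly many discs of radius $\delta/4$, centred more than $\delta$ from $\Delta_n$, joins $\operatorname{Exp}w$ to $\partial\mathcal V_n$. We lift this chain.

Since $m_0$ and $m_1$ are large, these paths, and the arcs of $\Gamma$ between their endpoints, have margin at least $1$. They stay a definite distance from $\mathcal D_n$, and $\mathbb Z\subset\mathcal D_n$. So (1) follows from Lemma 3.1(1) and Koebe's theorem. Part (2) follows from (2.1) and Lemma 3.1(3).

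For $n=0$, the same chains join outer points to a fixed large circle. The non-zero preimage of $0$ under $Q_\theta$ lies outside its closed Siegel disc, so a fixed path outside that disc joins it to the circle. For large $L$ the number $\alpha$ is close to $\theta$, and Theorem 2.1(4) keeps this path away from $\Delta$. This gives (1) and (2).

The last assertion is Lemma 2.6(2). ∎

Combining Lemmas 2.2, 2.3 and 3.2(1) gives the following.

**Lemma 3.3.** *Let $u\in\Sigma_n$ be central. Suppose that $\zeta=\operatorname{Exp}u\in B(0,r_*)\setminus\{\sigma_n\}$ has gate image $w$ with $\operatorname{Im}w\le-H$. Then $f^t(h_n(u))=h_{n+1}(w')$ for some $t$ and some outer state $w'$ with $2m_1\le\operatorname{Re}w'\le2m_1+1$, and*
$$\lambda_t(h_n(u))\approx|\zeta-\sigma_n|\,|h_n'(u)|.$$

### 3.3. Descending through light levels

If the levels $n,\dots,n+\ell-1$ are light, then $\alpha_n\cdots\alpha_{n+\ell-1}\approx\theta^\ell$.

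**Lemma 3.4.** *There is $y_*$ with the following property. Let $n\ge1$, let the levels $n,\dots,n+\ell-1$ be light, and let $u\in\Sigma_n$ be central with $\operatorname{Im}u\ge y_*$. Then there is $u'\in\Sigma_{n+\ell}$, of margin at least $2m_1$, with*
$$\operatorname{Im}u'\approx\theta^{-\ell}\operatorname{Im}u .$$
*There is also a conformal map $g$ on $B(u',2)$ such that $g(u')=u$, $|g'|\le2^{-\ell}$, and $f^t\circ h_n\circ g=h_{n+\ell}$ for some $t$. It sends points of $\mathcal D_{n+\ell}$ to points of $\mathcal D_n$.*

*Proof.* For $\ell=1$, let $w$ be the gate image of $\operatorname{Exp}u$, and let $u'$ be a suitable integer translate of $F_{n+1}(w)$. The map $F_{n+1}$ is close to a translation near $+i\infty$, so the inverse of this step sends $B(u',2)$ into $B(w,3)$. Follow it by a lift of $\psi$, which has derivative $O(r_*)$ with an absolute constant. This defines $g$, and $|g'|\le1/2$.

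A point of $\overline\Delta_n$ near $0$ has a preimage in $\overline\Delta_n$. That preimage is also near $0$, since $P$ has no other zero in $\overline V_0$. So the local inverse of $f_n$ at $0$ preserves $\overline\Delta_n$, and similarly at level $n+1$. With Lemma 2.4, this proves the last assertion.

Now iterate. By Lemma 2.3(2), successive heights satisfy $y_{j+1}=y_j/\alpha_{n+j}+O(\log y_j)$. The relative errors have small sum when $y_*$ is large. ∎

If the orbit of $x\in\Omega$ leaves $\Omega$, let $t$ be its last time in $\Omega$, and define the *final scale* $\varrho(x)=\lambda_t(x)$. Set $\varrho=0$ at all other points.

**Lemma 3.5.** *There is $j_0$ with the following property. Suppose that $n\ge1$ and that the levels $n,\dots,n+j_0$ are light. Then there are $k\le j_0$ and a disc of radius $\approx1$ centred on $\operatorname{Exp}^{-1}(\partial\mathcal V_n)$, such that each of its integer translates $B$ with $2B$ central satisfies:*

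1. *$2B\cap\mathcal D_n=\varnothing$, and $f^t\circ h_n=h_{n+k}\circ G$ on $2B$ for some $t$. Here $G$ is conformal with central values, $|G'|\approx1$, and $y_*\le\operatorname{Im}G\lesssim1$.*
2. *If $w\in B$ and $G(w)\in\mathcal D_{n+k}$, then $\varrho(h_n(w))\approx|h_n'(w)|$.*

*Proof.* We argue by compactness. It suffices to find uniform constants along a subsequence of any sequence of maps $f_n$ for which the number of consecutive light levels tends to infinity. We may assume that $f_n\to g\in\mathcal{IS}'_\theta$.

By (2.1), choose $x\in\partial\mathcal V_g$ with $g(x)\in\Delta_g$. Note that $g(x)\ne0$. By Lemma 2.4, some later iterate of $g(x)$ has the form $\Psi_g(w)$, where $w$ has margin greater than $m_1$. Pass to $\operatorname{Exp}w\in\Delta_{\mathcal Rg}$, and repeat. Each change of level raises the linearising radius to the power $1/\theta$. So after some number $k\ge1$ of levels, $\operatorname{Im}w>y_*$.

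This finite itinerary meets no critical point. On a fixed small disc about $x$, the same itinerary is defined for the approximating maps, and it converges uniformly. Lemma 3.1(2) now gives (1).

For (2), we first record a consequence of Lemma 2.5 and the injectivity of $g$ on $\overline\Delta_g$. If $\zeta$ is close to a given point of $\Delta_g$ and $f_n(\zeta)\in\overline\Delta_n$, then $\zeta\in\overline\Delta_n$. Apply this backwards along the itinerary, at each of its levels. It shows that $G(w)\in\mathcal D_{n+k}$ implies $F_n(w)\in\mathcal D_n$.

Apply it also at the preimage of $g(x)$ in $\Delta_g$. This gives a conformal map $\iota\ne\mathrm{id}$ on $2B$ such that $F_n\circ\iota=F_n$, and $\iota(w)\in\mathcal D_n$ whenever $F_n(w)\in\mathcal D_n$. By Lemma 3.1(3),
$$f^{q_n}\circ h_n=f^{q_n}\circ h_n\circ\iota .$$

Let $s<q_n$ be the largest integer such that $p=f^s\circ h_n$ differs from $p\circ\iota$ as a function on $2B$. Since $f$ is quadratic, $p+p\circ\iota=2\omega$.

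Suppose that $p(w)\in\overline\Delta$. Then $F_n(w)\in\mathcal D_n$, so $p(\iota(w))\in\overline\Delta$. Injectivity of $f$ on $\overline\Delta$ forces $p(w)=\omega$. This is impossible, since $F_n$ has no critical point in $2B$. Hence $p(2B)\subset\Omega$.

If $F_n(w)\in\mathcal D_n$, then $f(p(w))=f(p(\iota(w)))\in\overline\Delta$, so $s$ is the last time in $\Omega$. The Schwarz lemma for $p\colon2B\to\Omega$ gives $\varrho(h_n(w))\gtrsim|h_n'(w)|$ for $w\in B$. The reverse bound follows from $\varrho\le\lambda_0$. ∎

We call these discs $B$ *entrance discs*.

We can now choose $A$. Start from a point of $G(2B)$ and descend to level $n+L$ by Lemma 3.4, assuming that the levels passed are light. For large $L$, all points of the resulting disc $B(u',2)$ have height in
$$[c_1\theta^{-L},\,C_1\theta^{-L}],\tag{3.1}$$
where $c_1,C_1>0$ depend only on $M$. We set $A=20C_1$ and $N=\lceil\exp(A\theta^{-L})\rceil$. Thus $\log N\approx\theta^{-L}$. By Theorem 2.1(5),
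$$\operatorname{dist}(0,\partial\Delta_n)\gtrsim1\quad\text{if the levels }n,\dots,n+L-1\text{ are light.}\tag{3.2}$$
This applies to $n=0$ and to every level which directly follows a heavy one.

### 3.4. Falling into the Siegel disc

Near every outer state, a definite proportion of points fall into $\overline\Delta$ with little further expansion.

**Proposition 3.6.** *If $f^t(x)=h_n(w)$ for an outer state $w$, then $B(x,C\lambda_t(x))$ contains a set of area $\gtrsim\lambda_t(x)^2$ on which $\varrho\approx\lambda_t(x)$.*

*Proof.* Let $j_1>j_0$ be a large constant, and assume $L>j_1+1$. Suppose first that $n\ge1$ and that the levels $n,\dots,n+j_1$ are light. Choose an entrance disc $B$ at bounded distance from $w$. By Lemmas 3.2(1) and 3.5(2) and the pullback property, it suffices to show that $G(B)\cap\mathcal D_{n+k}$ has area $\gtrsim1$.

Let $b$ be the first heavy level after $n$. If there is none, let $b=n+j_1$. For each $u\in G(\frac12B)$, descend to level $b$ by Lemma 3.4. The height of $u'$ is as large as we please if $j_1$ is large.

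We claim that $B(u',1)\cap\mathcal D_b$ contains a disc of radius $1/10$. If $b$ is light, this follows from (3.2). If $b$ is heavy, take such a disc on which $|\arg(-\operatorname{Exp}(\cdot)/\sigma_b)|\le\pi/4$. By Lemma 2.3(3) and (3.2), its gate images lie in $\mathcal D_{b+1}$. The local inverse of $f_b$ at $0$ preserves $\overline\Delta_b$, so the disc lies in $\mathcal D_b$.

By Koebe's theorem, every $u\in G(\frac12B)$ is therefore the centre of a small disc in which $\mathcal D_{n+k}$ has definite density. These discs lie in $G(B)$ when $j_1$ is large. Vitali's covering lemma gives the required area bound.

In the remaining cases, we use the last assertion of Lemma 3.2 to move to deeper levels. If $n=0$, we move to level $1$. Otherwise some level $b\in[n,n+j_1]$ is heavy, and we move to level $b+1$. The strips $\Sigma_n,\dots,\Sigma_b$ then have width at most $M$. So by Lemma 3.2(1), the total distance travelled in $\Omega$ is bounded. The first case and the pullback property finish the proof. ∎

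## 4. Proof of the dimension estimates

In this section, we prove Theorem C. We write $J=J_\alpha$.

### 4.1. The lower bound

*Proof of Theorem C(2).* For each heavy level $b$ in the periodic part, fix an entrance disc $B_b$ of level $b+1$ whose centre has real part in $[2m_1,2m_1+1]$. Put $D_b=h_{b+1}(\overline B_b)$. Let $b'=b+L+1$ be the next heavy level.

For $u\in G(\frac14B_b)$, descend to level $b'$ by Lemma 3.4. By (3.1), the points $\zeta\in\operatorname{Exp}B(u',2)$ satisfy
$$N^{-1/2}\le|\zeta|\le N^{-c_2},\qquad c_2=c_1/A .$$
The disc $B(u',1)$ contains a disc of radius $1/10$ on which $|\arg(\zeta/\sigma_{b'})|\le\pi/4$. Lemmas 2.3(4) and 3.3 apply to all points of this disc.

By the Koebe and Vitali theorems, we obtain a set $X\subset h_{b+1}(\frac12B_b)$ of area $\gtrsim\operatorname{area}D_b$ with the following property. For each $x\in X$, some iterate $f^t(x)$ is at bounded distance from $D_{b'}$ in $\Omega$, and
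$$\lambda_t(x)\lesssim N^{-c_2}\operatorname{diam}D_b .$$

By the pullback property, $B(x,C\lambda_t(x))$ contains the image of $D_{b'}$ under a branch of $f^{-t}$, and this image has area $\gtrsim\lambda_t(x)^2$. Apply Vitali's lemma again. We find finitely many disjoint such images in $D_b$, of total area at least $c\operatorname{area}D_b$. Each has diameter at most $CN^{-c_2}\operatorname{diam}D_b$.

Iterate this construction. All the inverse branches extend univalently to the corresponding sets $h_{b+1}(2B_b)\subset\Omega$, so their distortion is uniformly bounded. We obtain nested finite families of compact sets. Each member has a proportion at least $c'$ of its area covered by the next family, and the $i$th family has diameters $O_\alpha((C'N^{-c_2})^i)$.

Points of the limit set have bounded orbits which never enter $\overline\Delta$. Every bounded Fatou component is eventually mapped to $\Delta$, so these points lie in $J$. McMullen's estimate for nested families [McM87, Proposition 2.2] gives
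$$\dim_{\mathrm H}J\ge2-\frac{\log(1/c')}{c_2\log N-\log C'}.$$
This proves the claim for large $L$. ∎

### 4.2. Good scales

For the upper bound we use a variant of mean porosity [KR97]. Fix a large constant $C_0$, depending only on $M$. An integer $k$ is *good for $z$* if, for at least one of the three functions
$$\phi=\operatorname{dist}(\cdot,J),\qquad\phi=\varrho,\qquad\phi=N\varrho,$$
the set
$$\{x\in B(z,C_02^{-k}):C_0^{-1}2^{-k}\le\phi(x)\le C_02^{-k}\}$$
has area at least $C_0^{-1}4^{-k}$.

**Lemma 4.1.** *Let $E$ be bounded. Suppose that every $z\in E$ has at least $p$ good integers in $[0,m]$. Then $N_{2^{-m}}(E)\lesssim_E4^m2^{-cp}$, where $c>0$ depends only on $C_0$.*

*Proof.* This is the John–Nirenberg argument. Mark a dyadic square of side $2^{-k}$ if $k$ is good for one of its points, and attach to it the corresponding set above. Each point of the plane lies in boundedly many attached sets. So the marked subsquares of any dyadic square $Q$ have total area at most $C\operatorname{area}Q$, for an integer $C$ depending only on $C_0$.

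Hence at most half of $Q$ is covered $2C$ or more times by its marked subsquares. By iteration, the part of a unit square which is covered $p$ times has area $\lesssim2^{-p/(2C)}$. Every dyadic square of side $2^{-m}$ which meets $E$ lies in such a part. ∎

### 4.3. The tail

From now on, assume that all sufficiently deep levels are light. We need McMullen's porosity argument [McM98], with constants which depend only on the tail.

**Lemma 4.2.** *There is $\varepsilon=\varepsilon(\alpha)>0$ such that:*

1. *if $x\in\partial\Delta$ and $r<\varepsilon$, then $B(x,r)\cap\Delta$ contains a disc of radius $\gtrsim r$;*
2. *if $y\in\Omega$ and $\operatorname{dist}(y,\Delta)<\varepsilon$, then $\Omega\setminus J$ contains a disc of radius $\gtrsim\operatorname{dist}(y,\Delta)$ at bounded distance from $y$ in $\Omega$.*

*Proof.* Choose $n\ge1$ with $\alpha_n=\theta$. By Lemma 3.1(1), an arc of $\partial\Delta$ is a conformal image of an arc of $\partial\Delta_n$. Every point of $\partial\Delta$ reaches this arc by a forward or backward orbit in $\partial\Delta$ along which $f$ is locally conformal. By Lemma 2.5, $\partial\Delta$ is locally a $K$-quasicircle, with $K$ depending only on $M$. This gives (1).

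By local reflection, the Riemann maps of both sides of $\partial\Delta$ are quasisymmetric on all sufficiently small boundary discs, with a modulus depending only on $K$. Let $\pi\colon\mathbb H\to\Omega$ be the universal covering obtained from the exterior map, and let $\tilde f\colon\mathbb R\to\mathbb R$ lift $f|_{\partial\Delta}$. The interior map conjugates $f$ to a rotation. So the iterates of $\tilde f$ are equicontinuous, and are quasisymmetric on short intervals with a modulus depending only on $K$.

Write $y=\pi(x+is)$ and $I=(x-s,x+s)$. Let $j\ge0$ be least such that $I'=\tilde f^j(I)$ contains a lift of $\omega$. The inverse of $\tilde f^j|_I$ extends to a univalent self-map of $\mathbb H$ which lifts $f^{-j}$. By reflection, it extends univalently to $\mathbb C\setminus(\mathbb R\setminus I')$.

Apply (1) at $\omega$ to the Fatou component $2\omega-\Delta$. We obtain a disc in $\pi^{-1}(2\omega-\Delta)$ whose radius, and whose distances to $\mathbb R$ and to $I'$, are all $\approx|I'|$. By quasisymmetry and Koebe's theorem, the inverse branch has derivative $\approx|I|/|I'|$ on the middle of $I'$, and hence also on this disc. Its image gives (2). ∎

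Fix a closed disc $B_0\subset\Omega$ whose interior meets $J$. Let $z\in J\cap B_0$ have a dense orbit in $J$. Then $z$ is not preperiodic, and its orbit stays in $\Omega$. Put
$$z_t=f^t(z),\qquad S(t)=-\log_2\lambda_t(z).$$
Then $S(0)=O_\alpha(1)$ and $S$ is increasing. Also $S(t)\to\infty$, since otherwise Koebe's theorem would make the iterates of $f$ bounded near $z$.

**Lemma 4.3.** *All but $O_\alpha(1)$ of the integers in $[S(t),S(t+1)]$ are good for $z$. All of them are good if $\operatorname{dist}(z_t,\Delta)<\varepsilon$.*

*Proof.* Let $r=\operatorname{dist}(z_t,\Delta)$. The map $f$ is univalent on $B(z_t,r)$. So the branch of $f^{-(t+1)}$ taking $z_{t+1}$ to $z$ is univalent on $B(z_{t+1},r|f'(z_t)|/4)$.

By Lemma 4.2(1), the disc $B(z_{t+1},2s)$ contains a disc in $\Delta$ of radius $\gtrsim s$ whenever
$$\operatorname{dist}(z_{t+1},\Delta)\le s<\min\{\varepsilon,\ r|f'(z_t)|/16\}.$$
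Pulling these discs back, and using $\phi=\operatorname{dist}(\cdot,J)$, proves the first claim.

If $r<\varepsilon$, the integers which remain are within $O(1)$ of these scales or of $S(t)$. Lemma 4.2(2) and the pullback property deal with the scale $S(t)$. Taking $C_0$ large proves the second claim. ∎

### 4.4. The itinerary of a point

We attach to $z$ a sequence of states $w_i$, of levels $n_i$, and increasing times $t_i$, such that $z_{t_i}=h_{n_i}(w_i)$. Start at time $0$ and level $0$. From a state $u$ of level $n$, make one of the following moves.

**Up move ($u$ outer).** If $n=0$, apply $F_0$. Otherwise, add to $u$ the least non-negative integer which brings it within $m_1+1$ of the right edge of $\Sigma_n$. The result $u'$ is again an outer state. Move to the state $F_{n-1}(\chi_{n-1}(u'))$ of level $n-1$.

**Down move ($u$ inner).** By Lemma 2.6, at most $T$ iterates of $f_n$ take $\operatorname{Exp}u$ to a point $\zeta\in B(0,r_*)$. As $z$ is not preperiodic, $\zeta\ne\sigma_n$. Let $w$ be the gate image of $\zeta$. The new state has level $n+1$, and is:

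- (a) a central integer translate of $F_{n+1}(w)$, if $\operatorname{Exp}w\in\mathcal V_{n+1}$;
- (b) the outer state given by Lemma 3.3, if $\operatorname{Im}w\le-H$;
- (c) the outer state $w$, otherwise.

By Lemma 3.1, each move is a locally conformal map $G_i$ with
$$f^{t_{i+1}-t_i}\circ h_{n_i}=h_{n_{i+1}}\circ G_i .$$
For a down move, put
$$Y_i=\log_2\frac1{\max\{|\zeta|,\alpha_n\}},\qquad Z_i=\max\Big\{0,\ \log_2\frac{|\sigma_n|}{8|\zeta-\sigma_n|}\Big\}.$$
For an up move, put $Y_i=Z_i=0$. By Lemma 2.3(4), $Z_i>0$ only in case (b).

On $\mathcal V_n$ we have $|f_n(x)|\approx|x|$ for $n\ge1$. For $n=0$, the same holds on $J$ by (3.2). So a down move has derivative $\lesssim1/|\zeta-\sigma_n|$, by Lemmas 2.2 and 2.3(1). An up move has bounded derivative. Thus
$$\log_2|G_i'(w_i)|\le C+Y_i+Z_i.\tag{4.1}$$

The next four lemmas account for the terms in this bound.

**Lemma 4.4.** *If $w_i$ is outer, then $\lfloor S(t_i)\rfloor$ is good for $z$, and $S(t_{i+1})\ge S(t_i)+c$.*

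*Proof.* The first claim is Proposition 3.6. For the second, suppose that $n=n_i\ge1$. The state $u'$ is at bounded distance from $1/\alpha_{n-1}$. By Lemma 3.2, the point $h_n(u')$ is at bounded distance from the image of an outer state of level $n-1$, and hence from $\Omega\setminus f^{-q_{n-1}}(\Omega)$. The move ends by applying $f^{q_{n-1}}$ to this point, so the expansion property applies. For $n=0$, use Lemma 3.2(2) directly. ∎

**Lemma 4.5.** *For every $p$, we have $\sum_{i<p}Y_i\lesssim p\,\theta^{-L}/L$.*

*Proof.* At a light level, $Y_i\lesssim1$. Consider a down move from a heavy level. Let $\ell\ge0$ be the number of consecutive down moves from light levels which immediately precede it.

This run begins at level $0$, or just after an up move, or at the level following a heavy level. In each case its initial height is bounded. After an up move this follows from (2.3), and in the other cases from (3.2).

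By Lemma 2.3(2), $\operatorname{Im}w_i\lesssim\theta^{-\ell}$. Also $Y_i\le\log_2(N+1)\lesssim\theta^{-L}$. Hence
$$Y_i\lesssim\theta^{-\min\{\ell,L\}}\lesssim(\ell+1)\,\theta^{-L}/L .$$
The runs are disjoint, so summing proves the lemma. ∎

**Lemma 4.6.** *The interval $[S(t_i),S(t_{i+1})]$ contains at least $Z_i-C$ integers which are good for $z$.*

*Proof.* Assume that $Z_i>0$, and write $n=n_i$ and $\sigma=\sigma_n$. Let $t\in[t_i,t_{i+1}]$ be a time at which $z_t=h_n(u)$ for a central lift $u$ of $\zeta$. Put $\lambda=\lambda_t(z)$.

By Lemmas 2.3(4) and 2.4, the disc $B(\sigma,|\sigma|/3)$ misses $\overline\Delta_n$. Lift it near $u$, apply $h_n$, and pull back by $f^t$. This gives a conformal map $g$ on the disc with $g(\zeta)=z$. Since $\overline\Delta_n$ meets the circle of radius $|\zeta|$ about $0$, we have $\rho(h_n(u))|h_n'(u)|\approx1$. Hence $|g'|\approx\lambda/|\sigma|$ on $B(\sigma,|\sigma|/4)$.

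Let $|\zeta-\sigma|\le s\le|\sigma|/8$, and put $r=\lambda s/|\sigma|$. The image under $g$ of the annulus $\{s/2<|\cdot-\sigma|<s\}$ has area $\approx r^2$ and lies in $B(z,Cr)$. By Lemma 3.3, each of its points reaches an outer state with scale $\approx\lambda s\approx\alpha_nr$.

By Proposition 3.6 and Vitali's lemma, $\varrho\approx\alpha_nr$ on a subset of $B(z,C'r)$ of area $\gtrsim r^2$. Since $\alpha_n\approx1$ or $\alpha_n\approx1/N$, the integer nearest to $-\log_2r$ is good.

This produces $Z_i-O(1)$ good integers. By Lemma 3.3, $\lambda_{t_{i+1}}(z)\approx\lambda|\zeta-\sigma|$. So all but $O(1)$ of them lie in the stated interval. ∎

**Lemma 4.7.** *There is $n_*=n_*(\alpha)\ge1$ such that, if $n_i,n_{i+1}\ge n_*$, then $\operatorname{dist}(z_t,\Delta)<\varepsilon$ for all $t_i\le t\le t_{i+1}$.*

*Proof.* Such a move splits into single steps of maps $f_n$ with $n\ge n_*$, taken at points of $\mathcal V_n$. Each step lifts to an identity $f^q\circ h_n=h_n\circ G$ on a disc $B(w,c)$. Here $w$ and $G(w)$ are central, and $G(B(w,c))\subset B(G(w),1)$. The set $\mathcal D_n$ comes within bounded distance of $w$, so $\operatorname{dist}(h_n(w),\Delta)\lesssim|h_n'(w)|$.

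Suppose that $y=f^s(h_n(w))$ has distance at least $\varepsilon$ from $\Delta$, where $0\le s\le q$. By Koebe's theorem, the inverse branch of $f^s$ sends $B(y,c'\varepsilon)$ into $h_n(B(w,c))$. By Lemma 3.1(1),
$$\operatorname{diam}f^{q-s}(B(y,c'\varepsilon))\lesssim_\alpha2^{-n}.$$
But $y\in J$, and the forward images of discs of a fixed radius centred on $J$ have diameters bounded below. This is a contradiction for large $n_*$. ∎

### 4.5. The upper bound

We can now count good scales.

*Proof of Theorem C(1).* Let $m\ge S(0)$, and let $g$ be the number of integers in $[0,m]$ which are good for $z$. We claim that
$$m\lesssim\frac{\theta^{-L}}L\,g+O_\alpha(1).\tag{4.2}$$

Call an index $i$ *shallow* if $i=0$, or if $w_i$ is outer and $n_i\le n_*$. Let $p$ be the last shallow index with $S(t_p)\le m$.

We first bound $S(t_p)$. By Lemma 4.4, the number of up moves before $p$ is $\lesssim g+O_\alpha(1)$. Since $n_p\le n_*$, the number of down moves exceeds this by at most $n_*$. So $p\lesssim g+O_\alpha(1)$. By Lemma 4.6, $\sum_{i<p}Z_i\lesssim g+O_\alpha(1)$. Now Lemma 3.2(1), (4.1) and Lemma 4.5 give
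$$S(t_p)\le\sum_{i<p}(C+Y_i+Z_i)+O_\alpha(1)\lesssim\frac{\theta^{-L}}L\,g+O_\alpha(1).$$

To prove (4.2), it remains to show that all but $O_\alpha(1)$ of the integers in $[S(t_p),m]$ are good. Let $p'>p$ be the first index at which the state is outer or has level $n_*$. Then $p'-p\le n_*+1$ and $n_{p'}\le n_*$. We consider two cases.

1. *The state $w_{p'}$ is outer.* Then $p'$ is shallow, so $S(t_{p'})>m$. Among the moves from $p$ to $p'$, only the last can have $Z_i>0$. By (4.1),
$$S(t_{p'})-S(t_p)\le Z_{p'-1}+O_\alpha(1).$$
Lemma 4.6 gives the assertion.

2. *The state $w_{p'}$ is inner.* Then none of these moves has type (b). Their gate images lie above height $-H$ and outside the sets $\mathcal D_n$, so they have imaginary part $O_\alpha(1)$. By Lemma 2.3(1), $t_{p'}-t_p=O_\alpha(1)$. From $p'$ onwards, the level stays at least $n_*$ until the next shallow index, if there is one, and by then $S$ exceeds $m$. Lemmas 4.3 and 4.7 give the assertion.

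This proves (4.2), uniformly in $z$. Points with dense orbits are dense in $J$, so Lemma 4.1 gives
$$\overline{\dim}_{\mathrm B}(J\cap\operatorname{int}B_0)\le2-cL\theta^L .$$
Some iterate of $f$ maps $J\cap\operatorname{int}B_0$ onto $J$, so the same bound holds for $J$. Since $\log N\approx\theta^{-L}$, the proof is complete. ∎

## 5. Consequences of the dimension estimates

In this section, we deduce Theorems A and B. Fix $M$, and take $L$ so large that
$$s:=2-\frac{cL}{\log N}<t:=2-\frac C{\log N}.$$
The set $\mathcal A$ is compact. The parameters in each part of Theorem C are dense in $\mathcal A$, since any finite initial word can be continued in either way.

### 5.1. Non-existence of the box dimension

**Lemma 5.1.** *The map $\alpha\mapsto J_\alpha$ is continuous on $\mathcal A$ in the Hausdorff metric.*

*Proof.* Repelling cycles persist, which gives lower semicontinuity. For upper semicontinuity, we show that Fatou points persist. This is clear for points which escape to infinity.

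Normalise the linearising maps to send $1$ to the critical point. They extend to uniformly quasiconformal homeomorphisms of $\mathbb C$. Any limit of these maps linearises the limiting polynomial on a Jordan domain whose boundary contains the critical point, and this domain must be the Siegel disc. So the Siegel disc varies continuously on $\mathcal A$. Every bounded Fatou component is eventually mapped to it, which completes the proof. ∎

The following stronger statement implies Theorem A.

**Theorem 5.2.** *For a residual set of $\alpha\in\mathcal A$,*
$$\dim_{\mathrm H}J_\alpha\le\underline{\dim}_{\mathrm B}J_\alpha\le s<t\le\overline{\dim}_{\mathrm B}J_\alpha=\dim_{\mathrm P}J_\alpha<2 .$$

*Proof.* For $k\in\mathbb N$, consider the following two conditions on $\alpha$.

- For some $r<1/k$, we have $N_r(J_\alpha)<r^{-s-1/k}$.
- For some $r<1/k$, the set $J_\alpha$ contains more than $r^{-t+1/k}$ points whose mutual distances exceed $2r$.

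Both conditions are open by Lemma 5.1, and dense by Theorem C. By Baire's theorem, they hold for all $k$ on a residual set. On this set, $\underline{\dim}_{\mathrm B}J_\alpha\le s$ and $\overline{\dim}_{\mathrm B}J_\alpha\ge t$.

Every non-empty relatively open subset of $J_\alpha$ is mapped onto $J_\alpha$ by an iterate, and so has the same upper box dimension. Hence $\dim_{\mathrm P}J_\alpha=\overline{\dim}_{\mathrm B}J_\alpha$. This number is less than $2$ by [McM98]. ∎

### 5.2. The hyperbolic dimension

*Proof of Theorem B.* The hyperbolic dimension is a lower semicontinuous function of the map [Shi98], and it is at most the Hausdorff dimension. By Theorem C(1), it is at most $s$ on a dense subset of $\mathcal A$, and therefore on all of $\mathcal A$.

Now let $\alpha$ be as in Theorem C(2). Its continued fraction is eventually periodic, so it is a quadratic irrational, and
$$\dim_{\mathrm{hyp}}J_\alpha\le s<t\le\dim_{\mathrm H}J_\alpha<2 .$$
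This proves the theorem. ∎
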